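\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\enspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{A Liouville Theorem and Propagation of Smallness\\ on the Square Lattice with Nonperiodic Conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider harmonic functions on $\Z^2$ for arbitrary edge conductances
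lying between two positive constants. We prove that such a function is
constant if it is bounded on a sufficiently large portion of the lattice.
This was previously known for constant and for periodic conductances. We also
obtain a three-square inequality whose error term has the optimal order
$e^{-cn}$, and a H\"older estimate from sets of large density with no error
term. All constants depend only on the bounds for the conductances. In the
proof, polynomials are replaced by finite-dimensional spaces that the
equation itself carries inward from the boundary. These spaces satisfy a
sampling inequality and approximate every harmonic function at a geometric
rate.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The potential in a network of resistors satisfies Kirchhoff's law at every
node. The same equation describes a reversible random walk in an
inhomogeneous medium. When the medium is disordered, little is known about
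the conductances except their size. We study unique continuation in the
plane with this information only.

Fix $\Lambda\geq1$, and give each nearest-neighbor edge $xy$ of $\Z^2$ a
conductance
\begin{equation}\label{eq:ellipticity}
 a_{xy}=a_{yx}\in[\Lambda^{-1},\Lambda].
\end{equation}
A real function $u$ is \emph{harmonic} in a set if
\begin{equation}\label{eq:harmonic}
 \sum_{y\sim x}a_{xy}\bigl(u(y)-u(x)\bigr)=0
\end{equation}
at every lattice point $x$ of that set. No periodicity, stationarity or slow
variation of the conductances is assumed.

On how much of the lattice can a nonconstant harmonic function be bounded?
In the continuous plane it can be bounded outside a strip. Buhovsky, Logunov,
Malinnikova and Sodin \cite{BLMS} discovered that the lattice is more rigid:
for $a\equiv1$, a harmonic function bounded on a $(1-\varepsilon)$ portion of
$\Z^2$ is constant. The problem addressed here is whether this remains true
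under \eqref{eq:ellipticity} alone.

The proof in \cite{BLMS} plays two growth estimates against each other. The
first is an exponential upper bound for functions that are bounded on most of
a square. The second is a lower bound, which comes from propagation of
smallness. The earlier literature divides in the same way.

For the upper bound, Bou-Rabee, Cooperman and Ganguly \cite{BCG} found a
topological argument that allows arbitrary uniformly elliptic conductances.
They deduced the Liouville theorem on periodic planar graphs with
\emph{periodic} conductances. Periodicity is needed for their lower bound.
Their paper is the closest to ours. Discrete unique continuation estimates of
this type are also central in the work of Ding and Smart \cite{DS} on the
Anderson--Bernoulli model.

For propagation of smallness, discrete three-ball inequalities were proved
for constant conductances by Guadie and Malinnikova \cite{GM} and by Lippner
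and Mangoubi \cite{LiMa}. Fern\'andez-Bertolin et al.\ \cite{FRRS} added lower
order terms by means of Carleman estimates. For periodic coefficients one has
the large-scale analyticity of Armstrong, Kuusi and Smart \cite{AKS}. In the
continuous plane, measurable coefficients can be treated by a quasiconformal
change of variables \cite{BN,AE}, but that change of variables does not act on
the lattice. To our knowledge, neither the three-ball inequality nor the
Liouville theorem was known for general conductances satisfying
\eqref{eq:ellipticity}. We prove both.

The obstacle is the lack of an approximating family. For constant or periodic
conductances, a harmonic function is exponentially close to a polynomial or
to a corrected polynomial, and one can apply the Remez inequality to the
approximant. Under \eqref{eq:ellipticity} a harmonic function has only
H\"older regularity, at every scale, so approximation by polynomials is too
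slow.

We use an idea of X.~Zhu \cite{Zhu}, who met a similar obstacle for the heat
equation on an interval with a time-dependent potential. There the Fourier
modes are replaced by their images under the evolution. The resulting
$N$-dimensional spaces inherit the limited oscillation of their data and
satisfy a sampling inequality with cost $e^{CN}$. The distance from a
solution to these spaces decays, and the two estimates are balanced by the
choice of $N$. We follow this scheme, with harmonic extension from the
boundary of a large box in place of the evolution.

Both estimates need new proofs, since the determinant comparison in
\cite{Zhu} relies on the order of points on a line. For the sampling estimate
we map the lattice to the rectangle tiling of Brooks, Smith, Stone and Tutte
\cite{BSST}. For a function in a transported space, the tiling covers each
point at most $2N$ times. We then adapt the length--area method for
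multivalent functions \cite{Hayman} and an induction over scales due to
Logunov and Malinnikova \cite{LM}. For the decay estimate we use the growth of
Gram determinants, a device from \cite{CM,LW}, and a greedy selection as in
\cite{DPW}.

Section~\ref{sec:framework} contains the main results and the construction of
the spaces. The two estimates are proved in Section~\ref{sec:estimates}.
In Section~\ref{sec:propagation} we derive the theorems from them and give
examples.

\section{Main results and the transported-subspace framework}\label{sec:framework}

Write $B_n=\Z^2\cap[-n,n]^2$ and $\partial B_n=B_n\setminus B_{n-1}$. The
conductances always satisfy \eqref{eq:ellipticity}. Positive constants
$c,C$ depend only on $\Lambda$ unless another dependence is indicated.

\begin{theorem}\label{thm:liouville}
There is $\varepsilon_*=\varepsilon_*(\Lambda)>0$ with the following
property. If $u$ is harmonic in $\Z^2$ and, for some $\sigma>0$,
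\[
 \limsup_{n\to\infty}
 \frac{\#\{x\in B_n:|u(x)|>\sigma\}}{\#B_n}<\varepsilon_*,
\]
then $u$ is constant.
\end{theorem}

The missing lower bound on growth is supplied by the next result.

\begin{theorem}\label{thm:density}
There are $\varepsilon_0,c,C>0$, depending only on $\Lambda$, such that the
following holds for $n\geq1$, $0<\varepsilon\leq\varepsilon_0$ and
$0<\sigma\leq M$. Let $u$ be harmonic with $|u|\leq M$ in $B_{2n}$, and let
$|u|\leq\sigma$ at all but at most $\varepsilon n^2$ points of $B_{2n}$. Then
\begin{equation}\label{eq:density}
 \max_{B_n}|u|\leq C\sigma^{1-\beta}M^{\beta},
 \qquad \beta=e^{-c/\sqrt\varepsilon}.
\end{equation}
\end{theorem}

If $u$ is small only on an inner square, an error term appears.
Proposition~\ref{prop:example} shows that its order cannot be improved.

\begin{theorem}\label{thm:three}
There are $\alpha\in(0,1)$ and $c,C>0$, depending only on $\Lambda$, such that
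the following holds for $n\geq1$ and $0<\sigma\leq M$. If $u$ is harmonic with
$|u|\leq M$ in $B_{4n}$ and $|u|\leq\sigma$ in $B_n$, then
\begin{equation}\label{eq:three}
 \max_{B_{2n}}|u|\leq C\sigma^{\alpha}M^{1-\alpha}+Ce^{-cn}M.
\end{equation}
\end{theorem}

We now set up the notation for the proofs. A \emph{square} is a set
$Q=z+[-\ell,\ell]^2$ with $z\in\R^2$. We write $\ell=\ell(Q)$, and $tQ$ is the
concentric square with $\ell(tQ)=t\ell$. Sums, maxima and oscillations of $u$
over $Q$ refer to lattice points. Distances in the domain are measured in the
maximum norm, and distances in $\mathbb C$ are Euclidean. Since
\eqref{eq:ellipticity} is preserved by lattice translations, we may assume
when convenient that the center of $Q$ is within $1/2$ of the origin.

Two standard estimates will be used. Let $u$ be harmonic in $2Q$, with
$\ell\geq100$. The Caccioppoli inequality states that
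\begin{equation}\label{eq:caccioppoli}
 \sum_{xy\subset\frac74Q}|u(x)-u(y)|^2\leq C\ell^{-2}\sum_{x\in2Q}|u(x)|^2 .
\end{equation}
The Harnack inequality \cite{Delmotte} states that
$\max_Qu\leq C\min_Qu$ if $u$ is nonnegative.

Let $u$ be harmonic in a square. A \emph{conjugate} of $u$ is a function $v$
on the faces incident to the lattice points of that square such that
\begin{equation}\label{eq:CR}
 v(p)-v(p')=a_{xy}\bigl(u(y)-u(x)\bigr),
\end{equation}
where $p$ is on the left and $p'$ on the right of the oriented edge $xy$.
By \eqref{eq:harmonic}, $v$ exists and is unique up to a constant. It is
harmonic on the dual lattice for the conductances $1/a_{xy}$.

We combine $u$ and $v$ into a continuous map. A \emph{cell} is a closed square
of side $1/2$ centered at a point of $\frac12\Z^2$. According to its center,
it is a vertex cell, an edge cell or a face cell. Each corner of a cell is the
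midpoint between a vertex $x$ and the center of an incident face $p$. At that
corner put
\[
 F_u=u(x)+iv(p),
\]
and extend $F_u$ bilinearly to each cell. The map $F_u$ depends linearly on
$u$, up to an imaginary constant, and $\re F_u=u$ at lattice points. The
following properties are immediate from \eqref{eq:CR}.
\begin{itemize}
\item[(F1)] On the cell of an edge $e=xy$, the map $F_u$ is affine. Its image
is a rectangle $T_e$ with sides $|u(x)-u(y)|$ and $a_{xy}|u(x)-u(y)|$. The
Jacobian is positive unless $T_e$ is a point.
\item[(F2)] $\re F_u$ is constant on each vertex cell, and $\im F_u$ is
constant on each face cell. The image of such a cell is a segment, covered by
the rectangles of the four adjacent edge cells.
\end{itemize}
Suppose that $\re w$ is not a value of $u$ and $\im w$ is not a value of $v$.
Then every preimage of $w$ is interior to an edge cell with positive
Jacobian. Hence, for almost every $w$, \emph{the Brouwer degree of $F_u$ at $w$
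equals the number of preimages}. We define the \emph{size} and the
\emph{valence} of $u$ on $Q$ by
\[
 \omega_u(Q)=\diam F_u(Q),\qquad
 \nu_u(Q)=\operatorname*{ess\,sup}_{w\in\mathbb C}\#\{z\in Q:F_u(z)=w\}.
\]
Both increase with $Q$, and $\osc_Qu\leq\omega_u(Q)$. We omit the subscript
$u$ when it is clear.

\begin{lemma}\label{lem:basic}
Let $\ell=\ell(Q)\geq100$.
\begin{itemize}
\item[\rm(i)] If $u$ is harmonic in $2Q$, then
\[
 \omega(Q)^2\leq C\sum_{xy\subset\frac74Q}|u(x)-u(y)|^2
 \leq C\ell^{-2}\sum_{x\in2Q}|u(x)|^2 .
\]
\item[\rm(ii)] If $u$ is harmonic in $4Q$ and $w\in\mathbb C$, there is a path
in $3Q$ of diameter at least $\ell/2$ on which $|F-w|\geq\omega(2Q)/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi$ be one of $\pm\re F,\pm\im F$. For any point $z$, there is a vertex
(for $\pm\re F$) or a face center (for $\pm\im F$) within distance $1$ of $z$
at which $\phi\geq\phi(z)$. By the maximum principle for $u$ or $v$, a primal
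or dual lattice path leads from there to the edge of the region of
harmonicity with $\phi\geq\phi(z)$ at all its nodes. Since $\phi$ is monotone
along each edge of this path, $\phi\geq\phi(z)$ on the whole path.

For (ii), choose $z\in2Q$ with $|F(z)-w|\geq\omega(2Q)/2$. The real or the
imaginary part of $F(z)-w$ has modulus at least $\omega(2Q)/4$. Follow the
corresponding path until it reaches the boundary of $3Q$.

For (i), let $S$ be the sum over edges in the statement. By \eqref{eq:CR},
$\int_{\frac32Q}|DF|^2\leq CS$. Fubini's theorem and the Cauchy--Schwarz
inequality give $s\in[5/4,3/2]$ such that the image of the boundary of $sQ$
has length at most $CS^{1/2}$. The paths above show that $\re F$ and $\im F$
take values on $Q$ only within their ranges on that boundary. This proves the
first inequality. The second is \eqref{eq:caccioppoli}.
\end{proof}

The valence is controlled by the oscillation of the boundary values.

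\begin{lemma}\label{lem:valence}
Let $u$ be harmonic in $B_{r-1}$. Suppose that the cycle $\partial B_r$ has at
most $2k$ edges whose endpoints carry different values of $u$. Then
$\nu(Q)\leq k$ for every square $Q\subset[-r+1,r-1]^2$. In particular,
\begin{equation}\label{eq:trivial-valence}
 \nu(Q)\leq C\ell(Q)\qquad
 \text{if $u$ is harmonic in $2Q$ and $\ell(Q)\geq100$.}
\end{equation}
\end{lemma}

\begin{proof}
The map $F$ is defined on $\Omega=[-r+\frac14,r-\frac14]^2$. Along
$\partial\Omega$, the function $\re F$ interpolates monotonically between
consecutive values of $u$ on $\partial B_r$. For almost every $w$, the curve
$F(\partial\Omega)$ therefore crosses the vertical line through $w$ at most
$2k$ times. Its winding number about $w$ is at most $k$, and this is the
number of preimages of $w$ in $\Omega$. The last assertion follows because
$\partial B_r$ has $8r$ edges.
\end{proof}

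We can now define the spaces that replace polynomials. For a noncorner point
$\xi\in\partial B_r$, let $P_\xi$ be the function that is harmonic in
$B_{r-1}$, equals $1$ at $\xi$, and vanishes on the rest of $\partial B_r$. A
\emph{transported space} of order $N$ is a space
\begin{equation}\label{eq:space}
 \E_N=\operatorname{span}\{1,P_{\xi_1},\ldots,P_{\xi_{2N}}\}.
\end{equation}
Its elements solve the equation exactly, whatever the conductances are. Their
boundary values are constant except at $2N$ points, so
Lemma~\ref{lem:valence} gives
\begin{equation}\label{eq:space-valence}
 \nu_g(Q)\leq2N\qquad\text{for all }g\in\E_N,\quad Q\subset[-r+1,r-1]^2 .
\end{equation}
This bound does not depend on the points $\xi_j$. We are thus free to choose
them so that $\E_N$ approximates well.

\section{Decay and sampling estimates}\label{sec:estimates}

We begin with the distance to $\E_N$, because this estimate is also needed in
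the proof of the sampling inequality. Put
\[
 \D_r(f,g)=\sum_{xy\subset B_r}a_{xy}\bigl(f(x)-f(y)\bigr)\bigl(g(x)-g(y)\bigr),
 \qquad \D_r(f)=\D_r(f,f).
\]

\begin{lemma}\label{lem:determinant}
Let $1\leq N\leq n$ and $m\geq4n$, and let $f_1,\ldots,f_{2N}$ be harmonic in
$B_m$. Then
\[
 \det\bigl(\D_n(f_i,f_j)\bigr)
 \leq(n/m)^{cN^2}\det\bigl(\D_m(f_i,f_j)\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that the left side is positive. Then $\D_r$ is positive definite
on $V=\operatorname{span}\{f_j\}$ for $n\leq r\leq m$, and $\dim V=2N$. Let
$n<r<m$ and $f\in V$. Summation by parts gives
\[
 \D_r(f)=\sum_{\substack{x\in\partial B_r,\ y\notin B_r\\ y\sim x}}
 a_{xy}f(x)\bigl(f(y)-f(x)\bigr)
 \leq C\Bigl(\sum_{\partial B_r}f^2\Bigr)^{1/2}
 \bigl(\D_{r+1}(f)-\D_r(f)\bigr)^{1/2}.
\]
Mark $N$ points on the cycle $\partial B_r$, with gaps at most $9r/N$. If $f$
vanishes at these points, the Poincar\'e inequality on the arcs between them
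gives
\[
 \sum_{\partial B_r}f^2\leq C(r/N)^2\bigl(\D_r(f)-\D_{r-1}(f)\bigr).
\]
Consequently $\D_{r+1}\geq(1+cN/r)\D_{r-1}$ on a subspace of $V$ of dimension
at least $N$. Also $\D_{r+1}\geq\D_{r-1}$ on all of $V$. By the min--max
principle, the Gram determinants satisfy
\[
 \det\D_{r+1}\geq(1+cN/r)^N\det\D_{r-1}\geq e^{c'N^2/r}\det\D_{r-1}.
\]
Multiply these inequalities for $r=n+1,n+3,\ldots$, with $r<m$. The sum of the
numbers $1/r$ is at least $\frac14\log(m/n)$.
\end{proof}

\begin{proposition}\label{prop:decay}
There are $R_0\geq10$ and $c_0>0$ such that the following holds for
$R\geq R_0$, $\ell=\ell(Q)\geq100$ and every integer $1\leq N\leq\ell$. There is
a transported space $\E_N$, whose elements $g$ are harmonic in $5Q$ and satisfy
$\nu_g(4Q)\leq2N$, with this property. For every $u$ harmonic in $RQ$, one can
choose $g\in\E_N$ and the conjugates so that
\begin{equation}\label{eq:decay}
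 |F_u-F_g|\leq R^{-c_0N}\osc_{RQ}u\qquad\text{on }5Q.
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1. We normalize the Poisson kernels.}
Let $n=\lceil10\ell\rceil$ and $m=\lfloor R\ell/6\rfloor$. For $R_0$ large,
$m\geq4n$ and $B_{5m}\subset RQ$. Take the kernels $P_\xi$ of the box $B_{5m}$
and set $K_\xi=P_\xi/P_\xi(0)$. By Harnack's inequality, $K_\xi\leq C$ in
$B_{2m}$. Hence $\D_m(K_\xi)\leq C$ by \eqref{eq:caccioppoli}.

\step{Step 2. We select the boundary points.}
We measure distances in the seminorm $\D_n^{1/2}$. Having chosen
$\xi_1,\ldots,\xi_{j-1}$, choose $\xi_j$ so that the distance $d_j$ from
$K_{\xi_j}$ to the span of the preceding kernels is as large as possible. Then
$d_1\geq d_2\geq\cdots$. Lemma~\ref{lem:determinant} and Hadamard's inequality
give
\[
 d_{2N}^{\,4N}\leq\prod_{j=1}^{2N}d_j^2
 =\det\bigl(\D_n(K_{\xi_i},K_{\xi_j})\bigr)\leq(n/m)^{cN^2}C^{2N}.
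\]
Define $\E_N$ by \eqref{eq:space}. Every $K_\xi$ is then within distance
$d_{2N}\leq C(n/m)^{cN/4}$ of $\E_N$. The bound on the valence is
\eqref{eq:space-valence}.

\step{Step 3. We approximate a general harmonic function.}
In $B_{5m-1}$ we have
\[
 u-u(0)=\sum_\xi\bigl(u(\xi)-u(0)\bigr)P_\xi(0)K_\xi,
 \qquad\sum_\xi P_\xi(0)=1 .
\]
So there is $g\in\E_N$ with $\D_n(u-g)^{1/2}\leq d_{2N}\osc_{RQ}u$.
Lemma~\ref{lem:basic}(i) gives $\omega_{u-g}(5Q)\leq Cd_{2N}\osc_{RQ}u$. Add
constants to $g$ and to its conjugate so that $F_u=F_g$ at the center of $Q$.
Since $n/m\leq C/R$, we obtain \eqref{eq:decay} once $R_0$ is large enough.
\end{proof}

We turn to functions of bounded valence. The next lemma is a lattice form of
the length--area principle. The restriction that $N$ be small compared with
$\ell$ is the source of the error term in \eqref{eq:three}.

\begin{lemma}\label{lem:length-area}
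For $0<\theta\leq1/2$ there is $A_\theta=A_\theta(\Lambda)\geq200$ with the
following property. Let $u$ be harmonic in $5Q$, and suppose that
\[
 \nu(4Q)\leq N,\qquad N\geq1,\qquad \ell=\ell(Q)\geq A_\theta N .
\]
If $\gamma,\gamma'\subset3Q$ are compact connected sets of diameter at least
$\theta\ell$, then
\begin{equation}\label{eq:length-area}
 \min_{\gamma'}|F-w|\leq e^{A_\theta N}\max_\gamma|F-w|
 \qquad(w\in\mathbb C).
\end{equation}
Moreover, for every square $q\subset3Q$ with $\ell(q)\geq\theta\ell$,
\begin{equation}\label{eq:doubling}
 \omega(2Q)\leq4e^{A_\theta N}\omega(q).
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1. We show that each intermediate circle meets many rectangles.}
Let
\[
 \max_\gamma|F-w|<\rho<\min_{\gamma'}|F-w|,\qquad
 \Gamma=\{z\in3Q:|F(z)-w|=\rho\}.
\]
Suppose that $\Gamma$ meets fewer than $\theta\ell$ cells. Then its projections
on both axes have measure less than $\theta\ell/2$. Consider all horizontal and
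vertical segments that cross $3Q$ from side to side and avoid $\Gamma$. Their
union is connected, and it meets both $\gamma$ and $\gamma'$. This contradicts
the intermediate value theorem. Thus $\Gamma$ meets at least $\theta\ell$
cells. By (F2), there are at least $\theta\ell/5$ edge cells in $4Q$ whose
rectangles $T_e$ meet the circle of radius $\rho$ about $w$.

\step{Step 2. We show that many of these rectangles are small.}
Put $h=80\pi\Lambda N/(\theta\ell)$. We take $A_\theta$ so large that
$h\leq1/4$. Let
\[
 W_\rho=\{\zeta\in\mathbb C:(1-h)\rho\leq|\zeta-w|\leq(1+h)\rho\}.
\]
If $T_e$ meets the circle and $\diam T_e\geq h\rho$, then $T_e\cap W_\rho$
contains a homothetic copy of $T_e$ of diameter $h\rho$. By (F1), that copy has
area at least $h^2\rho^2/(2\Lambda)$. The annulus $W_\rho$ has area
$4\pi h\rho^2$, and the rectangles cover almost every point at most $N$ times.
So there are at most $8\pi\Lambda N/h=\theta\ell/10$ such rectangles. Hence at
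least $\theta\ell/10$ edge cells in $4Q$ are mapped into $W_\rho$.

\step{Step 3. We count disjoint annuli.}
Take $\rho_0>\max_\gamma|F-w|$ and put $\rho_k=\rho_0e^{3hk}$. The annuli
$W_{\rho_k}$ are disjoint, and $4Q$ contains at most $256\ell^2$ cells. By
Step~2, at most $2560\ell/\theta$ of the radii $\rho_k$ are smaller than
$\min_{\gamma'}|F-w|$. Therefore
\[
 \min_{\gamma'}|F-w|\leq\rho_0\exp(7680\,h\ell/\theta)
 \leq\rho_0\exp(CN/\theta^2).
\]
Letting $\rho_0$ decrease proves \eqref{eq:length-area}. For
\eqref{eq:doubling}, take $\gamma=q$ and $w\in F(q)$, and let $\gamma'$ be the
path from Lemma~\ref{lem:basic}(ii).
\end{proof}

Lemma~\ref{lem:length-area} bounds growth by valence. We also need the
converse, which for holomorphic functions follows from Jensen's formula; see
\cite{NPS} for the corresponding comparison in the continuous plane. We obtain
it from the transported spaces by a Rouch\'e argument.

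\begin{lemma}\label{lem:jensen}
There are $R_1\geq R_0$ and $c_1,C_1>0$ such that, if $u$ is harmonic in
$2R_1Q$ and $\ell(Q)\geq100$, then
\[
 \omega(Q)\leq C_1e^{-c_1\nu(Q)}\,\omega(R_1Q).
\]
\end{lemma}

\begin{proof}
Write $A=A_{1/2}$, and fix $R_1\geq R_0$ with $R_1^{-c_0}\leq e^{-2A-5}$. We may
assume that $\omega_u(Q)>0$. Let
\[
 N=1+\Bigl\lceil\log\frac{\omega_u(R_1Q)}{\omega_u(Q)}\Bigr\rceil .
\]
It suffices to prove $\nu_u(Q)\leq CN$. If $\ell<2AN$, this follows from
\eqref{eq:trivial-valence}. Otherwise Proposition~\ref{prop:decay} gives $g$
with $\nu_g(4Q)\leq2N$ and
\[
 |F_u-F_g|\leq\eta:=\tfrac1{50}e^{-2AN}\omega_u(Q)\qquad\text{on }5Q.
\]
In particular, $\omega_g(2Q)\geq\omega_u(Q)/2$.

Fix $w\in\mathbb C$. By Lemma~\ref{lem:basic}(ii),
$|F_g-w|\geq\omega_u(Q)/8$ on a path in $3Q$ of diameter at least $\ell/2$.
Since $2\eta e^{2AN}<\omega_u(Q)/8$, inequality \eqref{eq:length-area} shows
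that every compact connected subset of $3Q$ on which $|F_g-w|\leq2\eta$ has
diameter less than $\ell/2$.

Let $U$ be the union of those components of
$\{z\in\operatorname{int}3Q:|F_g-w|<2\eta\}$ that meet $Q$. Then
$\overline U\subset2Q$, and $|F_g-w|=2\eta>|F_u-F_g|$ on $\partial U$. The maps
$F_u$ and $F_g$ therefore have the same degree on $U$ at $w$. Every solution of
$F_u=w$ in $Q$ belongs to $U$. For almost every $w$, both degrees count
preimages, so there are at most $2N$ such solutions.
\end{proof}

The two comparisons force the valence to drop somewhere when a square is
subdivided. This is the analogue of a lemma on doubling indices in \cite{LM}.

\begin{lemma}\label{lem:halving}
There are integers $J\geq2$, $\nu_*\geq1$ and a constant $C_2$ with the
following property. Let $u$ be harmonic in $5Q$, with
$\nu_*\leq\nu(4Q)\leq\ell(Q)/C_2$. If $Q$ is divided into $J^2$ equal squares,
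then one of them, $q$, satisfies $\nu(4q)\leq\nu(4Q)/2$.
\end{lemma}

\begin{proof}
Write $\nu=\nu(4Q)$ and $K=4R_1$. We take $J$ large and then
$C_2\geq\max\{100J,A_{1/2}\}$. Suppose that $\nu(4q)>\nu/2$ for all the
subsquares. Applying this to a central subsquare shows that
$\omega(\frac12Q)>0$.

If $Kq\subset Q$, Lemma~\ref{lem:jensen}, applied to $4q$, gives
$\omega(Kq)\geq C_1^{-1}e^{c_1\nu/2}\omega(q)$. At most $(K+2)^2$ subsquares
meet $Kq$, and $\omega(Kq)$ is at most the sum of their sizes. If $\nu_*$ is
large enough, independently of $J$, one of them, $q'$, therefore satisfies
\[
 \omega(q')\geq e^{c_1\nu/4}\omega(q).
\]
The centers of $q$ and $q'$ are at distance at most $(K+1)\ell(Q)/J$.

Start with a subsquare that meets $\frac12Q$ and has size at least
$J^{-2}\omega(\frac12Q)$. The step from $q$ to $q'$ can be made
$s=\lfloor J/(2K+2)\rfloor$ times. Together with \eqref{eq:doubling}, this gives
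\[
 J^{-2}e^{sc_1\nu/4}\,\omega(\tfrac12Q)\leq\omega(Q)
 \leq4e^{A_{1/2}\nu}\omega(\tfrac12Q).
\]
For $J$ large this is false for every $\nu\geq1$.
\end{proof}

When the valence is comparable to the side of the square,
Lemma~\ref{lem:length-area} no longer applies. At that scale we use the
exponential upper bound of Bou-Rabee, Cooperman and Ganguly \cite{BCG}. We
include a proof for the square lattice. It uses their idea of counting sign
changes around the set where $u$ is small, here through Euler's formula as in
Cauchy's rigidity lemma.

\begin{lemma}\label{lem:upper}
Let $\delta_0=10^{-3}$ and $b=8\Lambda^2$. Let $u$ be harmonic in $5Q$, with
$\ell=\ell(Q)\geq100$. If $|u|\leq1$ at all but at most $\delta_0\ell^2$ lattice
points of $5Q$, then $\max_{2Q}|u|\leq b^{2\ell}$.
\end{lemma}

\begin{proof}
Call a vertex of $5Q$ \emph{bad} if $|u|>1$ there. Suppose that
$|u(x_0)|>b^{2\ell}$ for some $x_0\in2Q$.

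\step{Step 1. We choose a level and a box.}
By the pigeonhole principle, there is $\rho=b^j$, with
$0\leq j<\lceil\ell\rceil$, such that at most $\delta_0\ell$ vertices of $5Q$
satisfy $\rho<|u|\leq b\rho$. Call these vertices \emph{intermediate}. Call a
vertex \emph{small} if $|u|\leq\rho$, and \emph{large} if $|u|>b\rho$.
Similarly, there is an integer $r\in[3.4\ell,4.6\ell]$ such that $\partial B_r$
contains at most $\delta_0\ell$ bad vertices.

\step{Step 2. We count sign changes from above.}
Let $\tilde u=0$ at small vertices and $\tilde u=u$ elsewhere. In the graph
$B_r$, contract each connected component of each level set of $\tilde u$ to a
point, and delete the loops. We obtain a connected plane multigraph with
$n_0\geq2$ vertices, $n_1$ edges and $n_2$ faces. The function $\tilde u$
differs at the two ends of each edge. Orient the edges toward the larger
value.

An \emph{angle} at a vertex $X$ is a pair of cyclically consecutive edges at
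$X$. Let $s(X)$ be the number of angles at $X$ formed by one incoming and one
outgoing edge. This number is even. There are $2n_1$ angles in total. Each face
has at least two angles that are not counted, namely at a maximum and at a
minimum of $\tilde u$ along its boundary walk. Euler's formula gives
\begin{equation}\label{eq:euler}
 \sum_X\bigl(s(X)-2\bigr)\leq2n_1-2n_2-2n_0=-4 .
\end{equation}
If $s(X)=0$, then the values of $u$ at the outer neighbors of the component
$X$ are all greater than $\max_Xu$ or all less than $\min_Xu$. By the maximum
principle, $X$ must meet $\partial B_r$. At most $2\delta_0\ell+1$ components
meet this cycle.

\step{Step 3. We count sign changes from below.}
The maximum principle gives a path of large vertices from $x_0$ to the
outside of $3Q$. After exchanging the coordinates if necessary, there are at
least $\ell-1$ consecutive rows of $3Q$, each containing a large vertex. Form
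from them at least $\ell/7$ disjoint strips of six rows. Discard the strips
that contain an intermediate vertex or at least $\ell$ bad vertices. At least
$\ell/8$ strips remain. Each contains a block of two columns and six rows
consisting of small vertices.

Fix such a strip and divide it into three pairs of adjacent rows. In each pair,
move horizontally from the block toward a large vertex. Stop just before the
first column in which one of the two vertices is not small, and hence is
large. We find a small vertex $x$, in the component of the block, with a large
horizontal neighbor $y$. The opposite horizontal neighbor and one vertical
neighbor of $x$ are small. Let $y'$ be the fourth neighbor. If $u(y)>b\rho$,
then \eqref{eq:harmonic} gives
\[
 u(x)-u(y')\geq\bigl(\Lambda^{-2}(b-1)-4\bigr)\rho>2\rho,
\]
so $u(y')<-\rho$. In the same way, $u(y')>\rho$ if $u(y)<-b\rho$. The edges $xy$
and $xy'$ are consecutive at $x$, and they remain consecutive after the
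contraction. They form an angle that is counted by $s$.

Different pairs of rows give different angles. If a component $X$ contains the
blocks of $k\geq1$ strips, then $s(X)-2\geq3k-2\geq k$. Hence
\[
 \sum_X\bigl(s(X)-2\bigr)\geq\ell/8-2(2\delta_0\ell+1)>0,
\]
which contradicts \eqref{eq:euler}.
\end{proof}

We can now prove the sampling inequality. By \eqref{eq:space-valence}, it
applies to every element of a transported space.

\begin{proposition}\label{prop:sampling}
There are $\delta_1\in(0,10^{-4}]$ and $C>0$ such that the following holds for
$N\geq1$, $\sigma>0$ and $\ell=\ell(Q)\geq100$. Let $u$ be harmonic in $5Q$, with
$\nu(4Q)\leq N$. If $|u|\leq\sigma$ at all but at most $\delta_1\ell^2$ lattice
points of $5Q$, then
\begin{equation}\label{eq:sampling}
 \max_Q|u|\leq e^{CN}\sigma .
\end{equation}
\end{proposition}

\begin{proof}
Assume that $\sigma=1$, and let $S=\{x\in\Z^2\cap5Q:|u(x)|>1\}$. We increase
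$C_2$ so that $C_2\geq\max\{100J,A_{1/J}\}$. A constant
$\delta_2\in(0,\delta_0]$ will be fixed in Step~3.

\step{Step 1. We follow a random sequence of subsquares.}
Choose $z$ uniformly in $Q$. Let $Q=Q_0\supset Q_1\supset\cdots$ be the squares
containing $z$ in the successive subdivisions into $J^2$ parts. The numbers
$\nu_j=\nu(4Q_j)$ do not increase. Let $\tau$ be the first index $j$ for which
\[
 \nu_j<\nu_*\qquad\text{or}\qquad\ell(Q_j)<C_2\nu_j .
\]
This stopping time is bounded, and $\ell(Q_\tau)\geq100$. On the event
$\{j<\tau\}$, inequality \eqref{eq:doubling} and Lemma~\ref{lem:halving} give
\[
 \omega(Q_j)\leq e^{C\nu_j}\omega(Q_{j+1}),\qquad
 \mathbb E[\nu_j-\nu_{j+1}\mid Q_j]\geq\frac{\nu_j}{2J^2}.
\]
Summing the second inequality, we obtain
$\mathbb E\sum_{j<\tau}\nu_j\leq2J^2N$. By Markov's inequality, the estimate
\begin{equation}\label{eq:descent}
 \omega(Q)\leq e^{CN}\omega(Q_\tau)
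\end{equation}
holds with probability at least $3/4$.

\step{Step 2. We control the density of $S$.}
The square $5Q_\tau$ lies within distance $6\ell(Q_\tau)$ of $z$. Apply the weak
type $(1,1)$ maximal inequality to the counting measure on $S$. It shows that
\begin{equation}\label{eq:terminal-density}
 \#(S\cap5Q_\tau)\leq\delta_2\ell(Q_\tau)^2
\end{equation}
fails with probability at most $C\delta_1/\delta_2$. We choose $\delta_1$ so that
this is at most $1/4$. Then there is a square $q=Q_\tau$ satisfying both
\eqref{eq:descent} and \eqref{eq:terminal-density}.

\step{Step 3. We estimate the last square.}
If $\ell(q)\leq C_2\nu_*N$, Lemmas~\ref{lem:upper} and~\ref{lem:basic}(i) give
$\omega(q)\leq Cb^{2\ell(q)}\leq e^{CN}$.

Otherwise $\ell(q)>C_2\nu_\tau$, so the sequence stopped because
$\nu_\tau<\nu_*$. Since also $\ell(q)\geq C_2\nu_*$, inequality
\eqref{eq:doubling} gives $\omega(2q)\leq C\omega(q)$. The square $q$ contains a
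lattice point outside $S$, so $|u|\leq1+\omega(2q)$ in $2q$. By
Lemma~\ref{lem:basic}(i) and \eqref{eq:terminal-density},
\[
 \omega(q)\leq C+C\sqrt{\delta_2}\,\bigl(1+\omega(2q)\bigr)
 \leq C+C\sqrt{\delta_2}\,\omega(q),
\]
with constants independent of $\delta_2$. Fix $\delta_2$ so small that the last
term can be absorbed. Then $\omega(q)\leq C$.

In both cases \eqref{eq:descent} gives $\omega(Q)\leq e^{CN}$. Finally, $Q$
contains a lattice point outside $S$, so $\max_Q|u|\leq1+\omega(Q)$.
\end{proof}

The constants in \eqref{eq:doubling} and \eqref{eq:sampling} do not depend on
the box from which $\E_N$ is transported. The rate in \eqref{eq:decay}, on the
other hand, improves as this box grows. For a large enough box, the decay
therefore outweighs the cost of sampling.

\section{Propagation of smallness and the Liouville theorem}\label{sec:propagation}

We first combine the two estimates on one square.

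\begin{lemma}\label{lem:interpolation}
There are $R\geq10$, $\alpha\in(0,1)$ and $c,C>0$ with the following property.
Let $\ell=\ell(Q)\geq100$ and $0<\sigma\leq M$, and let $u$ be harmonic with
$|u|\leq M$ in $RQ$.
\begin{itemize}
\item[\rm(a)] If $|u|\leq\sigma$ in $Q$, then
$\max_{2Q}|u|\leq C\sigma^\alpha M^{1-\alpha}+Ce^{-c\ell}M$.
\item[\rm(b)] If $|u|\leq\sigma$ at all but at most $\delta_1\ell^2$ lattice
points of $5Q$, then $\max_Q|u|\leq C\sigma^\alpha M^{1-\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ be the maximum to be estimated, and put
$N_*=\lfloor\ell/(2A_{1/2})\rfloor$. For $1\leq N\leq N_*$, take $g\in\E_N$ from
Proposition~\ref{prop:decay}. Then $|u-g|\leq2R^{-c_0N}M$ in $5Q$.

In case (a), inequality \eqref{eq:doubling} and Lemma~\ref{lem:basic}(i) give
\[
 \max_{2Q}|g|\leq\max_Q|g|+4e^{2A_{1/2}N}\omega_g(\tfrac12Q)
 \leq e^{CN}\max_Q|g| .
\]
In case (b), we apply Proposition~\ref{prop:sampling} to $g$. Either way,
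\[
 Y\leq e^{C_3N}\bigl(\sigma+2R^{-c_0N}M\bigr),
\]
with $C_3$ independent of $R$. Fix $R\geq R_0$ such that
$2e^{C_3}R^{-c_0}\leq e^{-1}$. Then
\begin{equation}\label{eq:splitting}
 Y\leq e^{C_3N}\sigma+e^{-N}M\qquad(1\leq N\leq N_*).
\end{equation}

Put $\alpha_0=1/(C_3+1)$ and $N_1=1+\lfloor\alpha_0\log(M/\sigma)\rfloor$. If
$N_1\leq N_*$, take $N=N_1$ to get $Y\leq C\sigma^{\alpha_0}M^{1-\alpha_0}$. If
$N_1>N_*$, take $N=N_*$ to get
\begin{equation}\label{eq:cutoff}
 Y\leq2e^{-N_*}M\leq Ce^{-c\ell}M .
\end{equation}
For $N_*=0$ this last bound is trivial. We have proved (a).

In case (b) we also have $Y\leq b^{2\ell}\sigma$, by Lemma~\ref{lem:upper}. Take
the geometric mean of this bound and \eqref{eq:cutoff}, with weights
$\alpha_1=c/(c+2\log b)$ and $1-\alpha_1$. The factors depending on $\ell$
cancel, and $Y\leq C\sigma^{\alpha_1}M^{1-\alpha_1}$. The lemma follows with
$\alpha=\min\{\alpha_0,\alpha_1\}$.
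\end{proof}

The main results now follow by iteration.

\begin{proof}[Proof of Theorems~\ref{thm:liouville}, \ref{thm:density} and~\ref{thm:three}]
Let $R$ and $\alpha$ be as in Lemma~\ref{lem:interpolation}.

\step{Step 1. We prove the three-square inequality.}
Assume that $M=1$ and put $\ell=n/R$. If $\ell<100$, then \eqref{eq:three}
holds for a suitable $C$. Otherwise consider squares $Q$ with $\ell(Q)=\ell$
and center in $[-2n,2n]^2$. Set $\mu(Q)=\max_Q|u|+e^{-c\ell}$.
Lemma~\ref{lem:interpolation}(a) gives
\[
 \mu(Q')\leq C\mu(Q)^\alpha
\]
whenever the centers of $Q$ and $Q'$ are at distance at most $\ell$. The square
centered at the origin has $\mu\leq\sigma+e^{-c\ell}$. Every point of $B_{2n}$ is
reached from the origin in at most $2R+1$ steps. This proves \eqref{eq:three},
with smaller values of $\alpha$ and $c$.

\step{Step 2. We prove the estimate from sets of large density.}
Take $\varepsilon_0=\delta_1/R^2$. If $\varepsilon n^2<1$, there are no
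exceptional points and \eqref{eq:density} is clear. Otherwise
$\ell=n\sqrt{\varepsilon/\delta_1}$ is at least $100$. The total number of
exceptional points is at most $\delta_1\ell^2$. So
Lemma~\ref{lem:interpolation}(b) applies to every square with $\ell(Q)=\ell$ and
$RQ\subset[-2n,2n]^2$. Define
\[
 L(r)=\log^+\bigl(\sigma^{-1}\max_{[-r,r]^2}|u|\bigr).
\]
Then
\[
 L(r)\leq(1-\alpha)L(r+R\ell)+C\qquad\text{whenever }r+R\ell\leq2n .
\]
Starting from $r=n$, this can be iterated
$s=\lfloor n/(R\ell)\rfloor\geq\sqrt{\delta_1/\varepsilon}/(2R)$ times. We obtain
\begin{equation}\label{eq:recursion}
 L(n)\leq(1-\alpha)^sL(2n)+C/\alpha\leq e^{-c/\sqrt\varepsilon}L(2n)+C .
\end{equation}
Since $L(2n)\leq\log(M/\sigma)$, this gives \eqref{eq:density}.

\step{Step 3. We prove the Liouville theorem.}
Fix $\varepsilon\leq\varepsilon_0$ with $e^{-c/\sqrt\varepsilon}\leq1/4$, and take
$\varepsilon_*=\min\{\varepsilon/25,\delta_0/121\}$. For all large $n$, the
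hypothesis of Theorem~\ref{thm:liouville} allows us to use
\eqref{eq:recursion}. It also allows us to use Lemma~\ref{lem:upper} for
$u/\sigma$ and $Q=[-n,n]^2$. Thus
\[
 L(n)\leq\tfrac14L(2n)+C,\qquad L(n)\leq2n\log b .
\]
It follows that $L(n)\leq4^{-j}2^{j+1}n\log b+2C$ for every $j\geq1$. Letting
$j\to\infty$ shows that $u$ is bounded. Harnack's inequality, applied to
$u-\inf u$ on arbitrarily large squares, shows that $u$ is constant.
\end{proof}

We finish with examples. The theorems apply to quasiperiodic conductances,
such as $a_{xy}=2+\cos(k\cdot(x+y))$ for any $k\in\R^2$. They also apply to
every realization of a random field with values in $[\Lambda^{-1},\Lambda]$. No
exceptional event or random minimal scale is involved.

The following construction is familiar for $a\equiv1$; see \cite{BLMS}. It shows
that the limitations in the theorems are present in every medium.

\begin{proposition}\label{prop:example}
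For any conductances satisfying \eqref{eq:ellipticity}, there is a harmonic
function $u$ on $\Z^2$ that vanishes for $x_1+x_2\leq0$ and satisfies
\[
 u(1,0)=1,\qquad |u(x)|\leq C^{\max\{x_1,x_2\}}\quad\text{for }x_1+x_2\geq1 .
\]
\end{proposition}

\begin{proof}
On the diagonal $\Delta_k=\{x_1+x_2=k\}$, mark the point
$(\lceil k/2\rceil,\lfloor k/2\rfloor)$. Set $u=0$ on $\Delta_k$ for $k\leq0$.
Prescribe the value $1$ at the marked point of $\Delta_1$, and the value $0$ at
the marked points of $\Delta_k$ for $k\geq2$.

The equation at a point of $\Delta_{k-1}$ involves two consecutive values on
$\Delta_k$, together with values on earlier diagonals. It therefore determines
$u$ on $\Delta_k$, moving away from the marked point in both directions. Each
new value $u(x)$ is a combination, with bounded coefficients, of four earlier
values. Each of these is either prescribed or taken at a point with a smaller
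value of $\max\{x_1,x_2\}$. Induction gives the bound.
\end{proof}

This function is nonconstant and vanishes on half of the lattice. Hence
$\varepsilon_*$ in Theorem~\ref{thm:liouville} cannot exceed $1/2$. Carrying
out the construction at $(n,n)$ instead of the origin gives a harmonic function
with
\[
 u=0\ \text{in }B_n,\qquad \max_{B_{2n}}|u|\geq1,\qquad
 \max_{B_{4n}}|u|\leq C^{3n}.
\]
So the error term in \eqref{eq:three} is optimal up to the value of $c$. We have
not determined the best value of $\varepsilon_*$, and we have not treated planar
graphs other than $\Z^2$.

\begin{thebibliography}{99}
\small

\bibitem{AE}
G.~Alessandrini and L.~Escauriaza,
Null-controllability of one-dimensional parabolic equations,
\emph{ESAIM Control Optim. Calc. Var.} 14 (2008), 284--293.

\bibitem{AKS}
S.~Armstrong, T.~Kuusi and C.~Smart,
Large-scale analyticity and unique continuation for periodic elliptic
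equations, \emph{Comm. Pure Appl. Math.} 76 (2023), 73--113.

\bibitem{BN}
L.~Bers and L.~Nirenberg,
On a representation theorem for linear elliptic systems with discontinuous
coefficients and its applications, in \emph{Convegno Internazionale sulle
Equazioni Lineari alle Derivate Parziali (Trieste, 1954)}, Cremonese, Rome,
1955.

\bibitem{BCG}
A.~Bou-Rabee, W.~Cooperman and S.~Ganguly,
Unique continuation on planar graphs, arXiv:2309.13728.

\bibitem{BSST}
R.~L. Brooks, C.~A.~B. Smith, A.~H. Stone and W.~T. Tutte,
The dissection of rectangles into squares,
\emph{Duke Math. J.} 7 (1940), 312--340.

\bibitem{BLMS}
L.~Buhovsky, A.~Logunov, E.~Malinnikova and M.~Sodin,
A discrete harmonic function bounded on a large portion of $\Z^2$ is constant,
\emph{Duke Math. J.} 171 (2022), 1349--1378.

\bibitem{CM}
T.~H. Colding and W.~P. Minicozzi II,
Weyl type bounds for harmonic functions,
\emph{Invent. Math.} 131 (1998), 257--298.

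\bibitem{Delmotte}
T.~Delmotte,
In\'egalit\'e de Harnack elliptique sur les graphes,
\emph{Colloq. Math.} 72 (1997), 19--37.

\bibitem{DPW}
R.~DeVore, G.~Petrova and P.~Wojtaszczyk,
Greedy algorithms for reduced bases in Banach spaces,
\emph{Constr. Approx.} 37 (2013), 455--466.

\bibitem{DS}
J.~Ding and C.~K. Smart,
Localization near the edge for the Anderson Bernoulli model on the two
dimensional lattice, \emph{Invent. Math.} 219 (2020), 467--506.

\bibitem{FRRS}
A.~Fern\'andez-Bertolin, L.~Roncal, A.~R\"uland and D.~Stan,
Discrete Carleman estimates and three balls inequalities,
\emph{Calc. Var. Partial Differential Equations} 60 (2021), article 239.

\bibitem{GM}
M.~Guadie and E.~Malinnikova,
On three balls theorem for discrete harmonic functions,
\emph{Comput. Methods Funct. Theory} 14 (2014), 721--734.

\bibitem{Hayman}
W.~K. Hayman,
\emph{Multivalent Functions}, 2nd ed., Cambridge University Press, 1994.

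\bibitem{LW}
P.~Li and J.~Wang,
Counting dimensions of $L$-harmonic functions,
\emph{Ann. of Math.} 152 (2000), 645--658.

\bibitem{LiMa}
G.~Lippner and D.~Mangoubi,
Harmonic functions on the lattice: absolute monotonicity and propagation of
smallness, \emph{Duke Math. J.} 164 (2015), 2577--2595.

\bibitem{LM}
A.~Logunov and E.~Malinnikova,
Lecture notes on quantitative unique continuation for solutions of second
order elliptic equations, in \emph{Harmonic Analysis and Applications},
IAS/Park City Math. Ser. 27, Amer. Math. Soc., 2020.

\bibitem{NPS}
F.~Nazarov, L.~Polterovich and M.~Sodin,
Sign and area in nodal geometry of Laplace eigenfunctions,
\emph{Amer. J. Math.} 127 (2005), 879--910.

\bibitem{Zhu}
X.~Zhu,
Observability from measurable sets for one-dimensional heat equations with
bounded spacetime potentials, arXiv:2610.05704 (2026).

\end{thebibliography}
\end{document}
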